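\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\renewcommand{\P}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathcal R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\Z}{\mathcal Z}
\newcommand{\sG}{\mathscr G}
\newcommand{\sH}{\mathscr H}
\newcommand{\sF}{\mathscr F}
\newcommand{\sC}{\mathscr C}
\newcommand{\sN}{\mathscr N}
\newcommand{\Mat}{\mathbb M}
\newcommand{\ovt}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
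\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Rigidity for graph products of diffuse von Neumann algebras:\\ when all automorphisms are local}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider graph products of arbitrary diffuse tracial von Neumann algebras over finite graphs in which no vertex is adjacent to all the others. We give a necessary and sufficient condition for every automorphism to be, up to an inner one, induced by isomorphisms between the vertex algebras. Under this condition we describe all stable isomorphisms and show that the fundamental group is trivial. The results apply to cycles of at least five cliques with arbitrary II$_1$ factors at the vertices, and to the factors of all non-cyclic right-angled Artin groups with finite outer automorphism group. For cycles of four cliques we construct automorphisms that are not of the expected form.
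\end{abstract}

\section{Introduction}

Graph products of groups, which go back to Green's thesis \cite{Gr90}, include direct and free products as well as right-angled Artin and Coxeter groups. Much is known about their automorphisms \cite{Se89,La95,GM19,EH26} and about their classification up to measure equivalence \cite{EH24}. The corresponding construction for von Neumann algebras is due to M\l otkowski \cite{Ml04} and to Caspers and Fima \cite{CF17}.

The symmetries of graph product factors were first investigated by Chifan, Davis and Drimbe \cite{CDD25}, by means of Popa's deformation/rigidity theory. Their graphs are cycles of cliques, and their vertex algebras come from icc property (T) groups with a strong form of unique prime factorization. For more general graphs, Borst, Caspers and Chen \cite{BCC24} and Drimbe and Vaes \cite{DV25} recovered the graph and the stable isomorphism classes of the vertex factors under solidity-type assumptions.

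The strongest results to date are those of Horbez and Ioana \cite{HI25}. For large classes of graphs they match the vertex algebras up to intertwining. When the graph has girth at least $5$ and no vertex of valence $0$ or $1$, and the vertex algebras are II$_1$ factors, they prove that the fundamental group is trivial. If in addition no star separates the graph, they compute the outer automorphism group. These two computations leave out the graphs that contain a triangle or a square, among them all cycles of cliques. They also leave out vertex algebras with non-trivial center. In this paper we remove both restrictions, and we find the exact range in which such a description of the automorphisms is valid.

\subsection{Statements of the main results}

Let $\sG$ be a non-empty finite simple graph. We write $\lk(v)$ for the set of neighbors of a vertex $v$ and put $\st(v)=\{v\}\cup\lk(v)$. We call $v$ a \emph{cone vertex} if $\st(v)=\sG$, and we say that $w$ \emph{dominates} $v$ if $w\ne v$ and $\st(v)\subseteq\st(w)$.

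The graph product of tracial von Neumann algebras $(\M_v,\tau_v)_{v\in\sG}$ is denoted by $\M=\sG\{\M_v\}$. For groups one has $\sG\{L(\Gamma_v)\}=L(\sG\{\Gamma_v\})$. If $\N=\sH\{\N_x\}$ is a second graph product, then a graph isomorphism $\sigma:\sG\to\sH$ and trace preserving $*$-isomorphisms $\M_v\to\N_{\sigma(v)}$ induce a $*$-isomorphism $\M\to\N$. As in \cite{GM19,CDD25}, such isomorphisms are called \emph{local}.

\begin{defn}\label{def:tight}
The graph product $\sG\{\M_v\}$ is \emph{tight} if all $\M_v$ are diffuse and:
\begin{enumerate}[(T1)]
\item for every vertex $v$, the graph $\sG\setminus\st(v)$ is non-empty and connected;
\item any two distinct non-adjacent vertices $v,w$ are joined by a path avoiding $\lk(v)\cap\lk(w)$;
\item distinct vertices have distinct stars;
\item $\M_w$ is a factor whenever $w$ dominates some vertex.
\end{enumerate}
\end{defn}

Tight graph products are II$_1$ factors. Our first result describes all stable isomorphisms between them.

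\begin{main}\label{A}
Let $\M=\sG\{\M_v\}$ and $\N=\sH\{\N_x\}$ be tight graph products. Let $t>0$ and let $\Theta:\M^t\to\N$ be a $*$-isomorphism. Then $t=1$, and $\Theta=\ad(u)\circ\phi$ for a unitary $u\in\N$ and a local isomorphism $\phi:\M\to\N$. In particular, the fundamental group of $\M$ is trivial.
\end{main}

None of the four conditions can be relaxed, whatever the vertex algebras are. Below, $\Sym(\M)$ is the group of those $\sigma\in\Aut(\sG)$ for which $(\M_v,\tau_v)\cong(\M_{\sigma(v)},\tau_{\sigma(v)})$ for all $v$.

\begin{main}\label{B}
Let $\M=\sG\{\M_v\}$ be a graph product of diffuse tracial von Neumann algebras over a graph with no cone vertex. Then every automorphism of $\M$ is the composition of an inner and a local automorphism if and only if the graph product is tight. In that case
\[
\Out(\M)\cong\Big(\prod_{v\in\sG}\Aut(\M_v,\tau_v)\Big)\rtimes\Sym(\M).
\]
\end{main}

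Conditions (T1), (T3) and (T4) exclude analogs of familiar automorphisms of graph product groups. The obstruction behind (T2) is of a different nature. It comes from automorphisms of a free product $\M_v*\M_w$ that fix $\M_v$ and conjugate $\M_w$ by a unitary of unbounded word length.

This obstruction is visible in the setting of \cite{CDD25}. A graph belongs to their class ${\rm CC}_1$ if its maximal complete subgraphs can be cyclically ordered as $\sC_1,\dots,\sC_n$, $n\ge4$, so that two of them meet exactly when they are consecutive, and each set $\sC_i^{\rm int}=\sC_i\setminus(\sC_{i-1}\cup\sC_{i+1})$ is non-empty. We refer to the sets $\sC_{i-1}\cap\sC_i$ and $\sC_i^{\rm int}$ as \emph{clusters}. We write $\M_K$ for the algebra generated by the $\M_v$, $v\in K$.

\begin{mcor}\label{C}
Let $\M=\sG\{\M_v\}$ and $\N=\sH\{\N_x\}$ be graph products of arbitrary II$_1$ factors, with $\sG,\sH\in{\rm CC}_1$.
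\begin{enumerate}[(1)]
\item Assume that $\sG$ and $\sH$ have at least five cliques, and let $\Theta:\M^t\to\N$ be a $*$-isomorphism. Then $t=1$. Moreover, there are a unitary $u\in\N$ and a bijection $\sigma$ between the clusters of $\sG$ and of $\sH$, preserving adjacency in both directions, such that $\Theta(\M_K)=u\N_{\sigma(K)}u^*$ for every cluster $K$.
\item If $\sG$ has four cliques, then $\M$ has an automorphism which is not of this form.
\end{enumerate}
\end{mcor}

Part (1) frees \cite[Theorem A]{CDD25} from all of its assumptions on the vertex factors. Unique prime factorization is needed only if one wants matching clusters to have the same number of vertices. Part (2) shows that \cite[Theorem A]{CDD25}, which is stated for $n\geq 4$, fails for $n=4$; see Remark \ref{rem:four}.

Theorem \ref{A} also applies to abelian vertex algebras. Let $A_\sG=\sG\{\mathbb Z\}$ be the right-angled Artin group of $\sG$.

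\begin{mcor}\label{D}
Assume that $\sG$ has at least two vertices and that $\Out(A_\sG)$ is finite. Then every graph product of diffuse tracial von Neumann algebras over $\sG$ is tight. In particular, $L(A_\sG)$ has trivial fundamental group and
\[
\Out(L(A_\sG))\cong\Aut([0,1],{\rm Leb})^{\sG}\rtimes\Aut(\sG).
\]
\end{mcor}

To our knowledge this is new already for the pentagon. The hypothesis is generic: for fixed $0<p<1$, it holds for the random graph $G(n,p)$ with probability tending to $1$ as $n\to\infty$ \cite{CF12,Da12}.

Theorems \ref{A} and \ref{B} contain the computation of outer automorphism groups in \cite{HI25}, since the graphs used there satisfy the hypothesis of Corollary \ref{D}. Along the way we answer a question from that paper on graphs containing squares (Remark \ref{rem:HI}). On the other hand, we do not recover the triviality of the fundamental group proved in \cite{HI25} for graphs of girth at least $5$ that have a separating star.

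The proof of Theorem \ref{A} has two parts. In Section \ref{sec:vertex} we match the vertex algebras up to intertwining. As in \cite{HI25}, this rests on the study of commuting subalgebras and on the absence of collapsible subgraphs, and the main external input is Vaes' theorem \cite{Va14}, which builds on \cite{Io15}. In Section \ref{sec:bridges} we assemble the resulting intertwiners into a single unitary. To do so we view spaces of intertwiners as analogs of cosets of full subgroups and prove a Helly property for them. This is modeled on the Helly property in the quasi-median geometry underlying \cite{GM19}, and it takes the place of the cancellation in cyclic relations from \cite[Section 5]{CDD25}.

\section{Preliminaries}

\subsection{Terminology}

All von Neumann algebras are tracial and have separable predual, with the exception of basic constructions. For a subalgebra $\P\subseteq p\R p$, we denote by $\Z(\P)$ its center and by $\sN(\P)$ the von Neumann algebra generated by the unitaries of $p\R p$ that normalize $\P$. For a subset $X\subseteq\R$, we denote by $[X]$ its $\sigma$-weakly closed linear span and by $\overline X$ its closed linear span in $L^2(\R)$. Its left support $\ell(X)$ is the smallest projection $p$ with $p\xi=\xi$ for all $\xi\in X$. The right support is defined similarly.

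Sets of vertices are identified with the subgraphs they induce. For $S\subseteq\sG$ we put $S^\perp=\bigcap_{v\in S}\lk(v)$, with $\emptyset^\perp=\sG$, and $\st(S)=S\cup S^\perp$. A cone vertex of $S$ is a vertex $v\in S$ with $S\subseteq\st(v)$. We abbreviate $\sG\setminus\{v\}$ to $\sG\setminus v$.

\subsection{Graph product von Neumann algebras}

Let $\M=\sG\{\M_v\}$ and let $W$ be the right-angled Coxeter group of $\sG$. Two reduced words represent the same element of $W$ exactly when they differ by swaps of consecutive adjacent letters. For $g\in W$ with reduced expression $v_1\cdots v_k$, let $\M_g^\circ$ be the span of the products $a_1\cdots a_k$, where $a_i\in\M_{v_i}$ has trace zero. Put $\M_1^\circ=\mathbb C1$ and $L^2_g=\overline{\M_g^\circ}$. By the construction in \cite{CF17},
\[
L^2(\M)=\bigoplus_{g\in W}L^2_g,\qquad L^2(\M_S)=\bigoplus_{g\in W_S}L_g^2,
\]
where $W_S$ is the subgroup generated by $S$. Thus the conditional expectations $E_S:\M\to\M_S$ satisfy $E_SE_T=E_{S\cap T}$. Also $\M_{\st(S)}=\M_S\ovt\M_{S^\perp}$. If $\sG=A\cup B$ and no edge joins $A\setminus B$ to $B\setminus A$, the normal form gives the usual decomposition
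\begin{equation}\label{eq:afp}
\M=\M_A*_{\M_{A\cap B}}\M_B.
\end{equation}
This applies in particular to $A=\st(v)$ and $B=\sG\setminus v$. The next computation is known \cite{BCC24,CdS24}; we include the short argument.

\begin{lem}\label{lem:coset}
Let $A,B\subseteq\sG$, and let $g$ have minimal length in $W_AgW_B$. Let $C_g$ be the set of vertices in $A\cap B$ adjacent to every letter of $g$. Then
\begin{equation}\label{eq:coset}
E_B(c'^*ac)=\tau(c'^*c)E_{C_g}(a)\qquad(a\in\M_A,\ c,c'\in\M_g^\circ).
\end{equation}
The space $H_g=\overline{\M_A\M_g^\circ\M_B}$ equals $\bigoplus_{h\in W_AgW_B}L^2_h$. As an $\M_A$-$\M_B$-bimodule it is a multiple of $L^2(\M_A)\otimes_{\M_{C_g}}L^2(\M_B)$.
\end{lem}

\begin{proof}
Let $g'$ also be minimal in its double coset. Take $k\in W_A$, $l\in W_B$ and $a\in\M_k^\circ$, $b\in\M_l^\circ$, $c\in\M_g^\circ$, $c'\in\M_{g'}^\circ$. The products $kg$ and $g'l$ are reduced, so $\langle ac,c'b\rangle=0$ unless $kg=g'l$. In that case $g=g'$. An initial letter of $k$ cannot be an initial letter of $g$, so it is an initial letter of $l$ and is adjacent to all letters of $g$. Inductively, $k=l\in W_{C_g}$. Then $ac=ca$ and $\langle ac,c'b\rangle=\tau(c'^*c)\tau(b^*a)$.

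This proves \eqref{eq:coset}, hence the last assertion, and also the orthogonality of distinct spaces $H_g$. Finally, each $h\in W_AgW_B$ is a reduced product $kgl$, so $L^2_h\subseteq H_g$.
\end{proof}

Applying the retraction $W\to W_C$ gives $W_C\cap W_AW_B=W_{A\cap C}W_{B\cap C}$. Hence the case $g=1$ yields
\begin{equation}\label{eq:triangle}
L^2(\M_C)\cap\overline{\M_A\M_B}=\overline{\M_{A\cap C}\M_{B\cap C}}.
\end{equation}

\subsection{Spaces of intertwiners}

Let $\P\subseteq p\R p$ and $\Q\subseteq q\R q$ be von Neumann subalgebras. An \emph{intertwiner} from $\P$ to $\Q$ is a finite row $V$ with entries in $p\R q$ such that $aV=V\psi(a)$ for all $a\in\P$, for some normal, possibly non-unital, $*$-homomorphism $\psi:\P\to\Mat_n(\Q)$.

\begin{thm}[{\cite[Theorem 2.1, Corollary 2.3]{Po06}}]\label{thm:popa}
There is a non-zero intertwiner from $\P$ to $\Q$ if and only if there is no sequence of unitaries $u_k\in\P$ with $\|E_\Q(\xi^*u_k\eta)\|_2\to0$ for all $\xi,\eta\in p\R q$.
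\end{thm}

In this case one writes $\P\prec\Q$. One writes $\P\prec^s\Q$ if $\P p'\prec\Q$ for all non-zero projections $p'\in\P'\cap p\R p$. We use two standard facts.
\begin{itemize}
\item If $\P\prec\Q$, then $\Q'\cap q\R q\prec\P'\cap p\R p$ \cite[Lemma 3.5]{Va08}.
\item If $\P\nprec\Q$, then $\A\nprec\Q$ for some abelian subalgebra $\A\subseteq\P$ \cite[Corollary F.14]{BO08}.
\end{itemize}

Let $\I(\P,\Q)$ be the $\sigma$-weakly closed span of the entries of all intertwiners from $\P$ to $\Q$, and let $\ell(\P,\Q)$ be its left support. The following properties are immediate from the definition, and will be used without comment.
\begin{itemize}
\item $\I(\P,\Q)$ is an $\sN(\P)$-$\sN(\Q)$-bimodule. So its left and right supports commute with $\sN(\P)$ and $\sN(\Q)$, respectively. It grows when $\P$ decreases or $\Q$ increases.
\item $\I(\P p',\Q q')=p'\I(\P,\Q)q'$ for projections $p'\in\P'\cap p\R p$ and $q'\in\Q'\cap q\R q$. Hence $\P\prec^s\Q$ if and only if $\ell(\P,\Q)=p$.
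\item $\I(\P,\Q)\,\I(\Q,\B)\subseteq\I(\P,\B)$. Hence $\P\prec\Q\prec^s\B$ implies $\P\prec\B$.
\end{itemize}

\begin{lem}\label{lem:frame}
Let $X\subseteq p\R q$ be a $\sigma$-weakly closed $\P$-$\Q$-bimodule with $X^*X\subseteq\Q$. There are finite rows $V_k$ with entries in $X$ such that the $V_kV_k^*$ are orthogonal projections which commute with $\P$ and have sum $\ell(X)$. Each $V_k$ is an intertwiner for $a\mapsto V_k^*aV_k$, and $X\subseteq\I(\P,\Q)$.
\end{lem}

\begin{proof}
Consider the finite von Neumann algebra $\left(\begin{smallmatrix}[XX^*]&X\\X^*&\Q\end{smallmatrix}\right)\subseteq\Mat_2(\R)$. The unit $\ell(X)$ of its first corner lies under the central support of the unit $q$ of its second corner. So there is a central partition of unity $(c_k)$ such that the center-valued trace of $\ell(X)c_k$ is at most $k$ times that of $q$. Then $\ell(X)c_k=V_kV_k^*$ for a row $V_k$ of length $k$ over $X$. This projection is central in $[XX^*]\supseteq\P\ell(X)$, so it commutes with $\P$. Thus $aV_k=V_k(V_k^*aV_k)$ for $a\in\P$. Finally, $\xi=\sum_kV_k(V_k^*\xi)$ for $\xi\in X$.
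\end{proof}

A family $(m_i)$ in $X$ with $\sum_im_im_i^*=\ell(X)$ will be called a \emph{frame} of $X$. The entries of the rows $V_k$ form a frame.

\subsection{Control of intertwiners in graph products}\label{sec:types}

Let $\M=\sG\{\M_v\}$ and let $\R$ be an \emph{amplification} of $\M$. By this we mean $\R=r\Mat_n(\M)r$ for a projection $r\ge e_{11}\otimes1$, with $\M$ identified with the upper left corner. Let $\P\subseteq p\R p$ be a von Neumann subalgebra.

The next lemma is the mixing argument of \cite{Po06,IPP08}. For graph products, versions of it and of its consequences appear in \cite{CDD25,BCC24,HI25}.

\begin{lem}\label{lem:control}
In the notation of Lemma \ref{lem:coset}, if $\P\nprec\M_{C_g}$, then $\I(\P,\M_A)^*\I(\P,\M_B)$ is orthogonal to $H_g$.
\end{lem}

\begin{proof}
Let $V,V'$ be intertwiners from $\P$ to $\M_A$ and $\M_B$, with homomorphisms $\psi,\psi'$. The matrix $E_A(V^*V)$ commutes with $\psi(\P)$. After cutting $\psi$ by its support, we may assume that this support is $\psi(p)$.

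If $U$ were a non-zero intertwiner from $\psi(\P)$ to $\M_{C_g}$ inside a matrix algebra over $\M_A$, then $VU$ would be an intertwiner from $\P$ to $\M_{C_g}$. It would be non-zero because $E_A(U^*V^*VU)=U^*E_A(V^*V)U\ne0$. So no such $U$ exists, and Theorem \ref{thm:popa} gives unitaries $u_k\in\P$ with
\[
\|E_{C_g}(a\,\psi(u_k)_{ij}\,a')\|_2\to0\qquad\text{for all $i,j$ and }a,a'\in\M_A.
\]
By \eqref{eq:coset} and density, $\langle\psi(u_k)_{ij}\,\eta\, b_k,\eta'\rangle\to0$ for all $\eta,\eta'\in H_g$ and all bounded sequences $b_k\in\M_B$. The entrywise projection $\xi$ of $V^*V'$ onto $H_g$ satisfies $\xi=\psi(u_k)\xi\psi'(u_k)^*$. Hence $\xi=0$.
\end{proof}

We say that $\P$ has \emph{type} $T\subseteq\sG$ if $\P\prec^s\M_T$ and $\P\nprec\M_{T'}$ whenever $T\not\subseteq T'$. A diffuse algebra cannot have type $\emptyset$.

\begin{lem}\label{lem:type}
\begin{enumerate}[(1)]
\item We have $\ell(\P,\M_A)\,\ell(\P,\M_B)=\ell(\P,\M_{A\cap B})$. There is a partition $p=\sum_{T}z_T$ into projections commuting with $\sN(\P)$ such that $\P z_T$ has type $T$ whenever $z_T\ne0$.
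\end{enumerate}
Assume now that $\P$ has type $T$. Put $X=\I(\P,\M_T)$ and let $T\subseteq A\subseteq\sG$.
\begin{enumerate}[(1)]
\setcounter{enumi}{1}
\item $\I(\P,\M_A)^*X\subseteq\overline{\M_A\M_{T^\perp}}$.
\item $X^*X\subseteq\M_{\st(T)}$ and $X\subseteq\I(\sN(\P),\M_{\st(T)})$. In particular, $\sN(\P)\prec^s\M_{\st(T)}$.
\item If $\zeta\in\Z(\M_A)$ is a projection and $\P\prec\M_A\zeta$, then $\P\prec\M_T\zeta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $\ell_A=\ell(\P,\M_A)$. Lemma \ref{lem:control}, applied to $\P(p-\ell_{A\cap B})$ and to all $g$, gives $\ell_A(p-\ell_{A\cap B})\ell_B=0$. Thus $\ell_A\ell_B=\ell_{A\cap B}$. Also $\ell_\sG=p$, by Lemma \ref{lem:frame}. Put $z_T=\prod_{v\notin T}\ell_{\sG\setminus v}\prod_{v\in T}(p-\ell_{\sG\setminus v})$.

(2) By Lemma \ref{lem:control} with $B=T$, only those $g$ with $C_g=T$ contribute. For these, $g\in W_{T^\perp}$ and $H_g\subseteq\overline{\M_A\M_{T^\perp}}$.

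(3) Apply (2) with $A=T$. Then apply Lemma \ref{lem:frame} to the $\sN(\P)$-$\M_{\st(T)}$-bimodule $X$.

(4) Take $0\ne\xi\in\I(\P,\M_A)\zeta$. As $\ell(X)=p$, there is $\eta\in X$ with $\xi^*\eta\ne0$. By (2), there are $a\in\M_A$ and $b\in\M_{T^\perp}$ with $0\ne\langle\xi^*\eta,ab\rangle=\langle\eta b^*,\xi a\rangle$. Since $\xi a=\xi a\zeta$ and $\eta b^*\in X$, we get $X\zeta\ne0$.
\end{proof}

\begin{cor}\label{cor:diffuse}
Assume that all $\M_v$ are diffuse, and let $S\subseteq\sG$.
\begin{enumerate}[(1)]
\item $\M_S$ has type $S$, and $\sN(\M_S)=\I(\M_S,\M_S)=\I(\M_S,\M_{\st(S)})=\M_{\st(S)}$.
\item $\M_S'\cap\M=\Z(\M_S)\ovt\M_{S^\perp}$. Here $\Z(\M_S)$ is the tensor product of the centers $\Z(\M_v)$ over the cone vertices $v$ of $S$.
\item If $\P$ is diffuse, then $\I(\P,\M_v)\subseteq\I(\sN(\P),\M_{\st(v)})$ for every vertex $v$.
\end{enumerate}
\end{cor}

\begin{proof}
If $v\notin T$, then by Lemma \ref{lem:coset} the $\M_v$-$\M_T$-bimodule $L^2(\M)$ is a multiple of the coarse one, so $\M_v\nprec\M_T$. Hence $\M_S$ has type $S$. Since $1\in\I(\M_S,\M_S)$, Lemma \ref{lem:type}(2) gives $\I(\M_S,\M_{\st(S)})\subseteq\M_{\st(S)}$. Each of the other three spaces in (1) lies between $\M_{\st(S)}$ and this one.

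By (1), $\M_S'\cap\M\subseteq\bigcap_{v\in S}\M_{\st(v)}=\M_C\ovt\M_{S^\perp}$, where $C$ is the set of cone vertices of $S$. This gives (2).

For (3), note that $\P\ell(\P,\M_v)$ is zero or has type $\{v\}$, and apply Lemma \ref{lem:type}(3).
\end{proof}

\subsection{Relative amenability}

Following \cite{OP10}, an algebra $\P\subseteq p\R p$ is \emph{amenable relative to} $\Q\subseteq\R$ if there is a $\P$-central positive functional on $p\langle\R,e_\Q\rangle p$ that restricts to the trace on $p\R p$. We then write $\P\lessdot\Q$. A non-unital subalgebra $\Q$ is first made unital.

We use the following standard properties; see \cite[Section 2]{OP10} and \cite[Lemma 2.6]{DHI19}. The relation $\lessdot$ is transitive and is implied by $\prec^s$. It is not affected by amplifications, and it persists in any larger ambient algebra. There is a largest projection $z\in\P'\cap p\R p$ with $\P z\lessdot\Q$, and it commutes with $\sN(\P)$.

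\begin{thm}[{\cite[Theorem A]{Va14}}]\label{thm:vaes}
Let $\R=\R_1*_\B\R_2$ be a tracial amalgamated free product, and let $\A\subseteq p\R p$ be amenable relative to $\R_1$ or $\R_2$. Then $\A\prec\B$, or $\sN(\A)\prec\R_i$ for some $i$, or $\sN(\A)\lessdot\B$.
\end{thm}

\section{Tight graph products}

We collect the combinatorial consequences of Definition \ref{def:tight}, and then give examples.

\begin{lem}\label{lem:graph}
Let $\M=\sG\{\M_v\}$ be tight.
\begin{enumerate}[(1)]
\item For every $v$ we have $\lk(v)^\perp=\{v\}$. The algebras $\M$ and $\M_{\lk(v)}$ are II$_1$ factors, and $\M_{\st(v)}'\cap\M=\Z(\M_v)$.
\item If $D\subseteq\sG$ is not complete and $\st(v)\subseteq\st(D)$ for all $v\in D$, then $\st(D)=\sG$.
\item Fix $y\in\sG$, and put $O=\bigcup_{v\notin\st(y)}\st(v)$ and $L=O\cap\st(y)$. Then $O\cup\lk(y)=\sG\setminus y$, $L^\perp=\{y\}$, and $\M_L$ is a factor. If $O\ne\sG\setminus y$, then $\M_y$ is a factor.
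\end{enumerate}
\end{lem}

\begin{proof}
(1) A vertex $w\in\lk(v)^\perp\setminus\{v\}$ is not adjacent to $v$ and satisfies $\lk(v)\cap\lk(w)=\lk(v)$. This contradicts (T2). So $\lk(v)^\perp=\{v\}$, and in particular $\lk(v)\neq\emptyset$. The graph $\sG$ has no cone vertex, and the cone vertices of $\lk(v)$ are the vertices dominating $v$. Now apply (T4) and Corollary \ref{cor:diffuse}(2).

(2) Take $v\in D$ with $D\not\subseteq\st(v)$. The connected graph $\sG\setminus\st(v)$ is the disjoint union of $D\setminus\st(v)$ and $\sG\setminus\st(D)$, and no edge joins these two sets. So the second one is empty.

(3) Put $B=\sG\setminus\st(y)$ and $A=\sG\setminus O$. The set $A$ consists of $y$ and the vertices it dominates, which gives the first and the last assertion. We have $\sG=A\sqcup L\sqcup B$, with no edge between $A$ and $B$. By (T1), a vertex $w$ with $L\subseteq\st(w)$ satisfies $A\subseteq\st(w)$ or $B\subseteq\st(w)$.

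Let $w\in L^\perp$. If $w\in B$, every path from $y$ to $w$ meets $L\subseteq\lk(y)\cap\lk(w)$, contrary to (T2). So $w\in A$. Then $B\not\subseteq\st(w)$, hence $\st(w)=A\cup L=\st(y)$, and $w=y$ by (T3). Finally, a cone vertex of $L$ dominates either $y$ or all vertices of $B$. So $\M_L$ is a factor by (T4).
\end{proof}

A graph is \emph{transvection-free} if $\lk(v)\not\subseteq\st(w)$ for all $v\ne w$. The \emph{flower} $\sF_n$, $n\ge4$, has vertices $b_i,w_i$ for $i\in\mathbb Z/n\mathbb Z$, and is the union of the triangles $\{b_i,w_i,b_{i+1}\}$.

\begin{lem}\label{lem:examples}
\begin{enumerate}[(1)]
\item Let $\sG$ be transvection-free with at least two vertices, and assume that $\sG\setminus\st(v)$ is connected for all $v$. Then $\sG$ satisfies (T1)--(T3), and no vertex dominates another.
\item The flower $\sF_n$ satisfies (T1) and (T3). It satisfies (T2) if and only if $n\ge5$.
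\end{enumerate}
\end{lem}

\begin{proof}
(1) Only (T2) needs an argument. Suppose that $L=\lk(v)\cap\lk(w)$ separates the non-adjacent vertices $v$ and $w$. Let $A$ be the component of $v$ in $\sG\setminus L$. The connected graph $\sG\setminus\st(v)$ contains $w$ and misses $L$, so $A\subseteq\st(v)$. Choose $v'\in\lk(v)\setminus\st(w)$. Then $v'\in A$, so $\lk(v')\subseteq A\cup L\subseteq\st(v)$, a contradiction.

(2) Removing a star leaves a non-empty arc of the cycle $(b_i)$, and each remaining $w_j$ is attached to this arc. So (T1) holds, and (T3) is clear. If $n\ge5$, two non-adjacent vertices have at most one common neighbor. Since $\sF_n$ has a Hamiltonian cycle, (T2) follows. If $n=4$, then $\lk(b_1)\cap\lk(b_3)=\{b_2,b_4\}$ separates $b_1$ from $b_3$.
\end{proof}

\section{Commuting subalgebras of graph products}

In this section $\M=\sG\{\M_v\}$ is any graph product and $\R$ is an amplification of $\M$. We begin with a consequence of Theorem \ref{thm:vaes}.

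\begin{lem}\label{lem:commuting}
Let $\P,\Q\subseteq p\R p$ be commuting von Neumann subalgebras, and let $y,y'$ be distinct non-adjacent vertices.
\begin{enumerate}[(1)]
\item If $\P\nprec\M_{\lk(y)}$, then $\Q\prec\M_{\sG\setminus y}$, or $\Q\prec\M_{\st(y)}$, or $\Q\lessdot\M_{\lk(y)}$. In particular, there is a non-zero projection $z\in\Q'\cap p\R p$ with $\Q z\lessdot\M_{\sG\setminus y}$ or $\Q z\lessdot\M_{\sG\setminus y'}$.
\item If $\P\nprec\M_{\sG\setminus y}$ and $\P\nprec\M_{\sG\setminus y'}$, then $\Q\lessdot\M_{\lk(y)}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose an abelian $\A\subseteq\P$ with $\A\nprec\M_{\lk(y)}$. Then $\Q\subseteq\sN(\A)$. Apply Theorem \ref{thm:vaes} to matrices over $\M_{\st(y)}*_{\M_{\lk(y)}}\M_{\sG\setminus y}$. For the second statement, note that $\st(y)\subseteq\sG\setminus y'$.

(2) Suppose not. Cutting by a projection that commutes with $\sN(\Q)\supseteq\P$, we may assume that $\Q$ has a type $T$ and that $\Q$ is not amenable relative to $\M_{\lk(y)}$. Then $T\not\subseteq\lk(y)$, that is, $y\notin T^\perp$. By Lemma \ref{lem:type}(3) we have $\P\prec\M_{\st(T)}$, so $y,y'\in\st(T)$. Hence $y\in T$, and (1) forces $T\subseteq\st(y)$. But then $y'\in\st(T)\subseteq\st(y)$, a contradiction.
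\end{proof}

The next lemma is due to Borst, Caspers and Chen \cite{BCC24}. We recall the argument, which follows \cite[Proposition 2.7]{PV14}.

\begin{lem}\label{lem:amenint}
If $\Q\subseteq p\R p$ satisfies $\Q\lessdot\M_A$ and $\Q\lessdot\M_B$, then $\Q\lessdot\M_{A\cap B}$.
\end{lem}

\begin{proof}
By adding to $\sG$, $A$ and $B$ a cone vertex carrying a matrix algebra, we may assume $\R=\M$. The relation $\Q\lessdot\M_A$ means that the $\M$-$\Q$-bimodule $L^2(\M)p$ is weakly contained in $L^2(\M)\otimes_{\M_A}L^2(\M)p$. Using both hypotheses, $L^2(\M)p$ is weakly contained in
\[
\mathcal K=L^2(\M)\otimes_{\M_A}L^2(\M)\otimes_{\M_B}L^2(\M)p.
\]
By Lemma \ref{lem:coset}, $\mathcal K$ is a direct sum of bimodules $L^2(\M)\otimes_{\M_C}L^2(\M)p$ with $C\subseteq A\cap B$. So the left action of $\M$ on $\mathcal K$ extends to an action of $\langle\M,e_{\M_{A\cap B}}\rangle$ commuting with the right action of $\Q$. The weak containment provides almost $\Q$-central, almost tracial vectors in a multiple of $\mathcal K$. A limit of the corresponding vector functionals is the required functional.
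\end{proof}

We also need a case of the description of relative amenability in \cite{CdS24}, in a form that allows corners.

\begin{lem}\label{lem:pingpong}
Let $y,y'$ be distinct non-adjacent vertices with $\M_y$ and $\M_{y'}$ diffuse. There is no non-zero projection $z\in\M_{\{y,y'\}}'\cap\M$ with $\M_{\{y,y'\}}z\lessdot\M_{\sG\setminus y}$.
\end{lem}

\begin{proof}
Let $F$ be the projection onto the sum of the spaces $L^2_g$ for which $g$ has $y$ as an initial letter. This set of $g$ is a union of cosets $gW_{\sG\setminus y}$, so $F\in\langle\M,e_{\M_{\sG\setminus y}}\rangle$. Let $a\in\M_y$ and $b\in\M_{y'}$ be Haar unitaries. For $k\ne0$ we have $(1-F)a^k(1-F)=0$ and $Fb^kF=0$. So the projections $a^k(1-F)a^{-k}$ are pairwise orthogonal, and so are the projections $b^kFb^{-k}$. An $\M_{\{y,y'\}}$-central positive functional must therefore vanish on both $1-F$ and $F$.
\end{proof}

\section{Vertex subalgebras of tight graph products}\label{sec:vertex}

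In this section and the next, $\M=\sG\{\M_v\}$ and $\N=\sH\{\N_x\}$ are tight. We assume that $\R$ is a II$_1$ factor with projections $e+f=1$ such that
\begin{equation}\label{eq:setup}
\M=e\R e,\qquad\N=f\R f.
\end{equation}
Thus $\R$ is an amplification of both $\M$ and $\N$. The situation is symmetric, so everything we prove also holds with $\M$ and $\N$ interchanged. Our goal here is the following.

\begin{thm}\label{thm:match}
There is a graph isomorphism $\alpha:\sG\to\sH$ such that $\M_v\prec^s\N_{\alpha(v)}$ and $\N_{\alpha(v)}\prec^s\M_v$ for all $v\in\sG$.
\end{thm}

Types of subalgebras of $\M$ are now taken with respect to $\N$, and conversely. By Lemmas \ref{lem:type}(1) and \ref{lem:graph}(1), $e$ is a sum of projections $z_T\in\Z(\M_v)$, $\emptyset\ne T\subseteq\sH$, such that $\M_vz_T$ has type $T$ whenever $z_T\neq0$. We call the non-zero $z_T$ the \emph{pieces} of $v$, and the corresponding $T$ the \emph{types} of $v$. If $\M_v$ is a factor, then $v$ has just one type.

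\begin{lem}\label{lem:return}
Let $z$ be a piece of $v$ of type $T$, and put $X=\I(\M_vz,\N_T)$. Let $\emptyset\ne D\subseteq T\subseteq\st(D)$, and let $\zeta\in\Z(\N_{\st(D)})$ be a projection with $X\zeta\ne0$.
\begin{enumerate}[(1)]
\item We have $\st(T)\subseteq\st(D)$ and $X\zeta\subseteq\I(\M_{\st(v)}z,\N_{\st(D)}\zeta)$.
\item If $\N_D\zeta\prec^s\M_v$, then $\N_D\prec\M_vz$, and $\st(x)\subseteq\st(T)$ for all $x\in D$.
\item If $y\in\lk(v)$ and $\M_y$ is a factor whose type is contained in $D^\perp$, then $\N_D\zeta\prec\M_{\lk(y)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from $T^\perp\subseteq D^\perp$ and Lemma \ref{lem:type}(3).

(2) The space $Y=\I(\N_D\zeta,\M_v)$ has left support $\zeta$. By Corollary \ref{cor:diffuse}(3), it lies in $\I(\N_{\st(D)}\zeta,\M_{\st(v)})$. Hence
\[
0\ne X\zeta Y\subseteq z\,\I(\M_v,\M_{\st(v)})=z\M_{\st(v)}.
\]
Since $z$ is central in $\M_{\st(v)}$, we get $Yz\ne0$, that is, $\N_D\zeta\prec\M_vz$. For $x\in D$ we thus have $\I(\N_x,\M_v)z\ne0$. Corollary \ref{cor:diffuse}(3) gives $\N_{\st(x)}\prec\M_{\st(v)}z\prec^s\N_{\st(T)}$, so $\st(x)\subseteq\st(T)$.

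(3) Let $R\subseteq D^\perp$ be the type of $y$. By (1), $\M_y\prec\N_{\st(D)}\zeta$, and so $\M_y\prec\N_R\zeta$ by Lemma \ref{lem:type}(4). Now pass to relative commutants. That of $\N_R\zeta$ contains $\N_D\zeta$, and that of $\M_y$ is $\M_{\lk(y)}$.
\end{proof}

The next two propositions are proved by induction on the number of vertices dominating $v$. By (T3), this number is strictly smaller for any vertex that dominates $v$.

\begin{prop}\label{prop:complete}
Every type of every vertex $v\in\sG$ is a complete subgraph of $\sH$.
\end{prop}

\begin{proof}
Suppose that a piece $z$ of $v$ has a type $T$ which is not complete. Put $X=\I(\M_vz,\N_T)$. Let $D$ be the set of vertices of $T$ that are not cone vertices of $T$, and put $J=\st(D)$. Then $T\subseteq J$, and $D$ is non-empty and has no cone vertex.

For each $S\subseteq\sG$, consider $\ell(\N_D,\M_S)$ and the largest projection $\zeta_S$ with $\N_{D^\perp}\zeta_S\lessdot\M_S$. These projections commute with $\N_J$. Since $J^\perp=\emptyset$, they belong to $\Z(\N_J)$. Together with $f$ they generate a finite dimensional algebra. Choose a minimal projection $\zeta$ of this algebra with $X\zeta\ne0$. We claim that
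\begin{equation}\label{eq:claim}
\N_D\zeta\prec\M_{\lk(y)}\qquad\text{for all }y\in\lk(v).
\end{equation}

\emph{Case 1: $y$ dominates $v$.} Then $\M_y$ is a factor, and its type $R$ is complete by induction. Since $\M_v\subseteq\M_{\st(y)}\prec^s\N_{\st(R)}$, we have $T\subseteq\st(R)$. The vertices of $R$ are cone vertices of $\st(R)$, so none of them lies in $D$. Hence $R\subseteq D^\perp$, and Lemma \ref{lem:return}(3) applies.

\emph{Case 2: there is $y'\in\lk(v)\setminus\st(y)$.} The space $X\zeta\subseteq X$ is an $\M_{\st(v)}$-$\N_{\st(T)}$-bimodule as in Lemma \ref{lem:frame}. So there is a non-zero finite row $V$ over $X\zeta$ such that $z_1=VV^*\le z$ is a projection commuting with $\M_{\st(v)}$, and $\psi(a)=V^*aV$ is a $*$-homomorphism from $\M_{\st(v)}$ to $\Mat_n(\N_J\zeta)$.

We first work inside the amplification $\Mat_n(\N_J)$ of the graph product $\N_J$. For $x\in D$ we have $\psi(\M_v)\nprec\N_{J\setminus x}$, because $\M_vz$ has type $T$. Each $x\in D$ has a non-neighbor in $D$, so Lemma \ref{lem:commuting}(2) gives $\psi(\M_{\lk(v)})\lessdot\N_{J\cap\lk(x)}$. By Lemma \ref{lem:amenint}, $\psi(\M_{\lk(v)})\lessdot\N_{D^\perp}$. As $\zeta$ is central in $\N_J$, we may replace $\N_{D^\perp}$ by $\N_{D^\perp}\zeta$. Conjugating by $V$, we obtain
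\begin{equation}\label{eq:relam}
\M_{\lk(v)}z_1\lessdot\N_{D^\perp}\zeta\qquad\text{inside }\R.
\end{equation}

Assume that $\N_D\zeta\nprec\M_{\lk(y)}$. Apply Lemma \ref{lem:commuting}(1), for the graph product $\M$, to the commuting algebras $\N_D\zeta$ and $\N_{D^\perp}\zeta$. It shows that $\zeta_S\zeta\neq0$ for $S=\sG\setminus y$ or $S=\sG\setminus y'$. By minimality of $\zeta$, we get $\N_{D^\perp}\zeta\lessdot\M_S$. Together with \eqref{eq:relam}, this gives $\M_{\{y,y'\}}z_1\lessdot\M_S$, contradicting Lemma \ref{lem:pingpong}. This proves \eqref{eq:claim}.

By minimality of $\zeta$, the relations \eqref{eq:claim} hold with $\prec^s$. Since $\bigcap_{y\in\lk(v)}\lk(y)=\{v\}$, Lemma \ref{lem:type}(1) yields $\N_D\zeta\prec^s\M_v$. By Lemma \ref{lem:return}(2),
\begin{equation}\label{eq:module}
\st(x)\subseteq\st(D)\qquad\text{for all }x\in D.
\end{equation}
Lemma \ref{lem:graph}(2) now gives $J=\sH$, so $\zeta=f$ and $\sN(\N_D)=\N$. By Corollary \ref{cor:diffuse}(3), $\M\prec\N\prec^s\M_{\st(v)}$. Thus $\st(v)=\sG$, contrary to (T1).
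\end{proof}

\begin{prop}\label{prop:single}
Let $z$ be a piece of $v$ of type $T$, and put $X=\I(\M_vz,\N_T)$. Then $T$ consists of a single vertex $x$, and every piece $\zeta$ of $x$ with $X\zeta\ne0$ has type $\{v\}$. If $\M_v$ is a factor, then $\M_{\lk(v)}\prec^s\N_{\lk(x)}$.
\end{prop}

\begin{proof}
Let $x\in T$. Since $T$ is complete, Lemma \ref{lem:return} applies with $D=\{x\}$. Let $\zeta$ be a piece of $x$ with $X\zeta\ne0$, and let $S$ be its type. By Proposition \ref{prop:complete}, with $\M$ and $\N$ interchanged, $S$ is complete. From $\M_{\st(v)}\prec\N_{\st(x)}\zeta\prec^s\M_{\st(S)}$ we get $\st(v)\subseteq\st(S)\subseteq\st(y)$ for all $y\in S$.

Suppose that $y\in S\setminus\{v\}$. Then $y$ dominates $v$, so $\M_y$ is a factor. By induction it has a type $\{x_y\}$, and $\M_v\subseteq\M_{\lk(y)}\prec^s\N_{\lk(x_y)}$. Hence $x\in T\subseteq\lk(x_y)$. Lemma \ref{lem:return}(3) gives $\N_x\zeta\prec\M_{\lk(y)}$, which contradicts $y\in S$. Therefore $S=\{v\}$.

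By Lemma \ref{lem:return}(2), $\st(x)\subseteq\st(T)\subseteq\st(x')$ for all $x'\in T$. As $x\in T$ was arbitrary, (T3) gives $T=\{x\}$.

Assume now that $\M_v$ is a factor, so that $\M_{\st(v)}'\cap\M=\mathbb Ce$. Let $\zeta_0\in\Z(\N_x)$ be the right support of $X$. By the above, $\N_x\zeta_0\prec^s\M_v$. If $\zeta_1,\zeta_2\le\zeta_0$ are non-zero projections in $\Z(\N_x)$, then $\N_x\zeta_1\prec\M_v\prec^s\N_x\zeta_2$. So $\zeta_1\N_{\st(x)}\zeta_2\neq0$ by Corollary \ref{cor:diffuse}(1), that is, $\zeta_1\zeta_2\ne0$. Thus $\N_x\zeta_0$ is a factor, and its relative commutant is $\N_{\lk(x)}\zeta_0$.

Passing to relative commutants in $\N_x\zeta_0\prec\M_v$, we obtain $\M_{\lk(v)}\prec\N_{\lk(x)}$. The projection $\ell(\M_{\lk(v)},\N_{\lk(x)})$ commutes with $\M_{\st(v)}$, so it equals $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:match}]
Write $v\approx x$ if $\{x\}$ is a type of $v$. By Proposition \ref{prop:single} and its symmetric version, this holds exactly when $\{v\}$ is a type of $x$, and every vertex of either graph is related to some vertex of the other.

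Let $v\approx x$ and $v'\approx x'$, with $v'\in\lk(v)$. We show that $x'\in\lk(x)$. Put $X=\I(\M_v,\N_x)$ and choose a piece $\zeta$ of $x$ with $X\zeta\ne0$. It has type $\{v\}$. Let $z'$ be the piece of $v'$ of type $\{x'\}$. The left support of $X\zeta$ is a non-zero projection in $\M_v$, and $\M_v,\M_{v'}$ are in tensor position. So $z'X\zeta\ne0$, and Lemma \ref{lem:return}(1) gives $\M_{v'}z'\prec\N_{\st(x)}\zeta$. Hence $x'\in\st(x)$. If $x'=x$, then Lemma \ref{lem:type}(4) gives $\M_{v'}z'\prec\N_x\zeta\prec^s\M_v$, which is impossible.

Thus $\approx$ preserves adjacency, and by symmetry it does so in both directions. Suppose $v\approx x$ and $v\approx x''$. Given $x'\in\lk(x)$, choose $v'\approx x'$. Then $v'\in\lk(v)$, and so $x'\in\lk(x'')$. Hence $x''\in\lk(x)^\perp=\{x\}$. By symmetry, $\approx$ is the graph of an isomorphism $\alpha$. Every vertex now has exactly one piece, which gives the conclusion.
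\end{proof}

\begin{rem}\label{rem:HI}
A set $D$ satisfying \eqref{eq:module} is called \emph{collapsible}. Instead of tightness, assume that the vertex algebras are diffuse, that $\sG$ and $\sH$ are transvection-free with no isolated vertex, and that their only collapsible subgraphs with at least two vertices are unions of connected components. Then (T3), (T4) and Lemma \ref{lem:graph}(1) still hold. The only other use of tightness in this section came after \eqref{eq:module}. At that point we now get $D^\perp=\emptyset$, so $\zeta=f$ and $\M_{\st(v)}\prec\N_D\prec^s\M_v$, which is again a contradiction.

So Theorem \ref{thm:match} holds for these graphs as well. In other words, the square-freeness assumption in \cite[Theorem A]{HI25} can be weakened to the assumption that all components are strongly reduced. This was asked in \cite[Remark 1.2(1)]{HI25}.
\end{rem}

\section{A Helly property for spaces of intertwiners}\label{sec:bridges}

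We keep the setting \eqref{eq:setup} and identify $\sH$ with $\sG$ through $\alpha$. The goal of this section is the following.

\begin{thm}\label{thm:unitary}
There is $u\in e\R f$ with $uu^*=e$, $u^*u=f$ and $u^*\M_vu=\N_v$ for all $v\in\sG$.
\end{thm}

\begin{defn}
Let $A\subseteq\sG$. An \emph{$A$-bridge} is a $\sigma$-weakly closed $\M_A$-$\N_A$-bimodule $X\subseteq e\R f$, with left support $e$ and right support $f$, such that $XX^*\subseteq\M_A$ and $X^*X\subseteq\N_A$.

An $A$-bridge $X$ and a $B$-bridge $Y$ \emph{meet} if $X\cap Y$ has left support $e$ and right support $f$. In that case $X\cap Y$ is an $(A\cap B)$-bridge.
\end{defn}

The basic example is $u\N_A$, where $u$ is a partial isometry from $f$ to $e$ with $u^*\M_Au=\N_A$.

Let $X$ be an $A$-bridge. The orthogonal projection $P_X$ of $eL^2(\R)f$ onto $\overline X$ is the restriction of the conditional expectation onto the von Neumann algebra $\M_A+X+X^*+\N_A$. So it is $\M_A$-$\N_A$-bimodular, and it maps $e\R f$ onto $X$. For any frame $(m_i)$ of $X$,
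\begin{equation}\label{eq:proj}
P_X(\xi)=\sum_im_i\,E_{\N_A}(m_i^*\xi).
\end{equation}
If a bridge $Z$ is contained in $X$, then a frame of $Z$ is a frame of $X$. Hence $X=[Z\N_A]$, and symmetrically $X=[\M_AZ]$.

\begin{lem}\label{lem:star}
For every vertex $v$, the space $X_v=\I(\M_v,\N_v)$ is a $\st(v)$-bridge.
\end{lem}

\begin{proof}
By Theorem \ref{thm:match} and Lemma \ref{lem:type}(3), $X_v$ is an $\M_{\st(v)}$-$\N_{\st(v)}$-bimodule with left support $e$, and $X_v^*X_v\subseteq\N_{\st(v)}$. The symmetric statements hold for $X_v'=\I(\N_v,\M_v)$. Moreover, $X_vX_v'\subseteq\I(\M_v,\M_v)=\M_{\st(v)}$. If $(m_i)$ is a frame of $X_v'$ and $\xi\in X_v$, then $\xi^*=\sum_im_i(\xi m_i)^*\in X_v'$. By symmetry $X_v^*=X_v'$, and the lemma follows.
\end{proof}

We next give a criterion for two bridges to meet.

\begin{lem}\label{lem:meet}
Let $X$ be an $A$-bridge and $Y$ a $B$-bridge. If $(A\cap B)^\perp\subseteq A$, then $X$ and $Y$ meet.
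\end{lem}

\begin{proof}
Put $C=A\cap B$ and $Z=\I(\M_C,\N_C)$. By Lemma \ref{lem:frame}, $X\subseteq\I(\M_C,\N_A)$ and $Y\subseteq\I(\M_C,\N_B)$. So $\M_C\prec^s\N_C$ by Lemma \ref{lem:type}(1). Since each $\M_v$ has type $\{v\}$, it follows that $\M_C$ has type $C$. By Lemma \ref{lem:type}(2) and the hypothesis,
\[
X^*Z\subseteq\N_A,\qquad Y^*Z\subseteq\overline{\N_B\N_{C^\perp}}.
\]
Expanding in a frame of $X$, the first inclusion gives $Z\subseteq X$. By bimodularity, $P_Y$ maps intertwiners from $\M_C$ to $\N_C$ to such intertwiners. Thus $P_Y(Z)\subseteq Z\cap Y\subseteq X\cap Y$.

Let $r\in\M_C$ be the left support of $X\cap Y$, and take $\eta\in(e-r)Y\subseteq Y$. For $\xi\in Z$, $b\in\N_B$ and $c\in\N_{C^\perp}$, we have $\xi c^*\in Z$, and therefore
\[
\langle\eta^*\xi,bc\rangle=\langle\xi c^*,\eta b\rangle=\langle P_Y(\xi c^*),\eta b\rangle=0.
\]
The second inclusion above now gives $\eta^*Z=0$. As $\ell(Z)=e$, we get $\eta=0$. So $(e-r)Y=0$ and $r=e$. The statement about the right support follows by interchanging $\M$ and $\N$.
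\end{proof}

The following is the Helly property mentioned in the introduction.

\begin{thm}\label{thm:helly}
If finitely many bridges meet pairwise, then their intersection is a bridge.
\end{thm}

\begin{proof}
It suffices to treat three bridges. Indeed, that case shows that the intersection of the first two bridges meets each of the others, and we conclude by induction.

So let $X,Y,Z$ be pairwise meeting bridges over $A,B,C$. A frame $(m_i)$ of $X\cap Y$ is a frame of both $X$ and $Y$, and $m_i^*m_j\in\N_{A\cap B}$. By \eqref{eq:proj}, $P_XP_Y=P_{X\cap Y}$. The same applies to the other two pairs, so $P_X,P_Y,P_Z$ commute.

Let $r\in\M_{A\cap B\cap C}$ be the left support of $X\cap Y\cap Z$. Take $\xi\in(e-r)(X\cap Z)\subseteq X\cap Z$ and $\eta\in Y\cap Z$. Then $\xi^*\eta\in\N_C$, and also
\[
\xi^*\eta=\sum_i(m_i^*\xi)^*(m_i^*\eta)\in\overline{\N_A\N_B}.
\]
By \eqref{eq:triangle}, $\xi^*\eta\in\overline{\N_{A\cap C}\N_{B\cap C}}$.

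Let $a\in\N_{A\cap C}$ and $b\in\N_{B\cap C}$. Since the projections commute, $P_Y(\xi a)\in X\cap Y\cap Z$. Hence $P_Y(\xi a)=rP_Y(\xi a)=P_Y(r\xi a)=0$. As $\eta b^*\in Y$, we obtain
\[
\langle\xi^*\eta,ab\rangle=\langle\eta b^*,\xi a\rangle=\langle\eta b^*,P_Y(\xi a)\rangle=0.
\]
Thus $\xi^*(Y\cap Z)=0$. Since $Y$ and $Z$ meet, $\xi=0$. Since $X$ and $Z$ meet, $r=e$. The right support is handled symmetrically.
\end{proof}

We will apply this theorem to bridges over the complements of vertices.

\begin{prop}\label{prop:covertex}
For every $y\in\sG$ there is a $(\sG\setminus y)$-bridge.
\end{prop}

\begin{proof}
Let $O$ and $L$ be as in Lemma \ref{lem:graph}(3). If $v$ and $w$ are adjacent, then $(\st(v)\cap\st(w))^\perp=\emptyset$, so $X_v$ and $X_w$ meet by Lemma \ref{lem:meet}. If moreover $v,w\notin\st(y)$, then
\[
[X_v\N_O]=[(X_v\cap X_w)\N_O]=[X_w\N_O].
\]
By (T1), the space $Y=[X_v\N_O]$ is therefore the same for all $v\notin\st(y)$. So it is invariant on the left under all the corresponding algebras $\M_{\st(v)}$, and these generate $\M_O$. Symmetrically, $[\M_OX_v]$ is invariant on the right under $\N_O$. Each of these two spaces thus contains the other, and $Y$ is an $O$-bridge. If $O=\sG\setminus y$, we are done.

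Otherwise, Lemma \ref{lem:graph}(3) shows that $\M_y,\N_y,\M_L,\N_L$ are factors and that $L^\perp=\{y\}$. By Lemma \ref{lem:meet}, $Z=X_y\cap Y$ is an $L$-bridge. Since $\M_L$ is a factor, Lemma \ref{lem:frame} gives a finite row $V$ over $Z$ with $VV^*=e$. Put $q=V^*V\in\Mat_n(\N_L)$.

The map $\psi(a)=V^*aV$ is an isomorphism from $\M$ onto $q\Mat_n(\N)q$, and it carries $\M_L$ onto $q\Mat_n(\N_L)q$. Taking relative commutants twice, by means of Corollary \ref{cor:diffuse}(2), we find
\[
\psi(\M_y)=q(1\otimes\N_y),\qquad\psi(\M_{\lk(y)})=q\Mat_n(\N_{\lk(y)})q.
\]
As $aV=V\psi(a)$ and the entries of $V$ form a frame of $Z$, we get $\M_{\lk(y)}Z\subseteq[Z\N_{\lk(y)}]$. Also $\M_OZ\subseteq Y=[Z\N_O]$. Since $O\cup\lk(y)=\sG\setminus y$, the space $[Z\N_{\sG\setminus y}]$ is invariant on the left under $\M_{\sG\setminus y}$. By symmetry it equals $[\M_{\sG\setminus y}Z]$, and so it is a $(\sG\setminus y)$-bridge.
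\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unitary}]
Choose a $(\sG\setminus y)$-bridge $Y_y$ for each $y\in\sG$. Let $y\ne y'$ and put $C=\sG\setminus\{y,y'\}$, so that $C^\perp\subseteq\{y,y'\}$. If both $y$ and $y'$ were in $C^\perp$, they would be cone vertices or have the same link. This is excluded by (T1) and Lemma \ref{lem:graph}(1). So $C^\perp$ is contained in $\sG\setminus y$ or in $\sG\setminus y'$, and $Y_y$ meets $Y_{y'}$ by Lemma \ref{lem:meet}.

By Theorem \ref{thm:helly}, $\bigcap_yY_y$ is an $\emptyset$-bridge. A suitably normalized non-zero element $u$ of it satisfies $uu^*=e$ and $u^*u=f$. Since $u\in Y_y$, we have $u^*\M_{\sG\setminus y}u\subseteq\N_{\sG\setminus y}$ and $u\N_{\sG\setminus y}u^*\subseteq\M_{\sG\setminus y}$. Intersecting over all $y\ne v$ gives $u^*\M_vu=\N_v$.
\end{proof}

\section{Automorphisms of graph product von Neumann algebras}

\subsection{Non-local automorphisms}

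Throughout this subsection, $\M=\sG\{\M_v\}$ has diffuse vertex algebras and $\sG$ has no cone vertex. Thus $\M$ is a II$_1$ factor and $\bigcap_v\M_{\st(v)}=\mathbb C1$. Call an automorphism $\theta$ \emph{standard} if $\theta=\ad(c)\circ\phi$ for a unitary $c$ and a local automorphism $\phi$. Let $\sigma$ be the graph automorphism underlying $\phi$. By Corollary \ref{cor:diffuse}(1), for $S\subseteq\sG$ and any unitary $a\in\M$,
\begin{equation}\label{eq:standard}
\theta(\M_S)=a\M_Sa^*\quad\Longrightarrow\quad\sigma(S)=S\ \text{ and }\ a^*c\in\M_{\st(S)}.
\end{equation}

We start with the automorphisms responsible for (T2). The unitary used below is a classical one from the structure theory of two free projections.

\begin{prop}\label{prop:exotic}
If (T2) fails, then $\M$ has a non-standard automorphism.
\end{prop}

\begin{proof}
Let $v,w$ be non-adjacent vertices separated by $L=\lk(v)\cap\lk(w)$. Write $\sG=A\sqcup L\sqcup B$, with $v\in A$, $w\in B$ and no edge between $A$ and $B$. Choose self-adjoint unitaries $s\in\M_v$ and $r\in\M_w$ of trace zero. Then $h=sr$ is a Haar unitary, and
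\[
u=\operatorname{sign}(\operatorname{Im}h)
\]
is a self-adjoint unitary commuting with $\M_L$. Since $rhr=h^*$, we have $rur=-u$, that is, $uru=-r$.

Put $\B=\M_L\ovt\{r\}''$, and let $\P$ be generated by $\M_{A\cup L}$ and $\B$. By \eqref{eq:afp} and associativity of amalgamated free products,
\[
\P=\M_{A\cup L}*_{\M_L}\B,\qquad\M=\P*_\B\M_{B\cup L}.
\]
The first decomposition gives a trace preserving automorphism $\beta$ of $\P$ that fixes $\M_{A\cup L}$ pointwise and sends $r$ to $-r$. As $u\in\P$, the map $\ad(u)\circ\beta$ is an automorphism of $\P$, and it fixes $\B$ pointwise. By the second decomposition, it extends to an automorphism $\theta_0$ of $\M$ which is the identity on $\M_{B\cup L}$. Then $\theta=\ad(u)\circ\theta_0$ is the identity on $\M_{A\cup L}$ and equals $\ad(u)$ on $\M_{B\cup L}$.

If $\theta$ were standard, \eqref{eq:standard} would give $c\in\M_{\st(v)}$ and $uc\in\M_{\st(w)}$. Then $u\in\M_{\st(w)}\M_{\st(v)}$. Since $u\in\M_{\{v,w\}}$, equation \eqref{eq:triangle} gives $u\in\overline{\M_w\M_v}$. This space is orthogonal to $h\in\M^\circ_{vw}$. But $\tau(uh^*)=-2i/\pi\ne0$, a contradiction.
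\end{proof}

The remaining obstructions are analogs of partial conjugations and of transvections.

\begin{prop}\label{prop:classical}
If (T1), (T3) or (T4) fails, then $\M$ has a non-standard automorphism.
\end{prop}

\begin{proof}
Suppose that $\sG\setminus\st(y)=A\sqcup B$, where $A,B$ are non-empty and no edge joins them. Let $u\in\M_y$ be a non-scalar unitary. We have $\M=\M_{A\cup\st(y)}*_{\M_{\lk(y)}}\M_{B\cup\lk(y)}$, and $u$ commutes with $\M_{\lk(y)}$. So $\theta=\ad(u)\circ(\ad(u^*)*{\rm id})$ is an automorphism. It is the identity on $\M_A$ and equals $\ad(u)$ on $\M_B$. If it were standard, then \eqref{eq:standard}, applied to a vertex of $A$ and to a vertex of $B$, would give $c,u^*c\in\M_{\sG\setminus y}$. Then $u\in\M_y\cap\M_{\sG\setminus y}=\mathbb C1$, a contradiction.

If (T3) or (T4) fails, there is a vertex $w$ dominating a vertex $v$ such that either
\begin{enumerate}[(a)]
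\item $\M_w$ is not a factor, or
\item $\M_v$ and $\M_w$ are factors and $\st(v)=\st(w)$.
\end{enumerate}
Choose a projection $p\in\M_w$, $p\neq0,1$, and a trace preserving automorphism $\beta\ne{\rm id}$ of $\M_v$. In case (a) take $p$ central. In case (b) take $\beta=\ad(b)$ inner. Define an automorphism $\gamma$ of $\M_w\ovt\M_v$ as follows. In case (a), it is ${\rm id}\otimes\beta$ on $\M_wp\ovt\M_v$ and the identity on the complement. In case (b), $\gamma=\ad(pb+1-p)$.

Extend $\gamma$ to $\M_{\st(v)}$ by the identity on the remaining tensor factor. Then extend it to an automorphism $\theta$ of $\M$, by the identity on $\M_{\sG\setminus v}$ in case (a) and on $\M_{\sG\setminus\{v,w\}}$ in case (b). This is possible by \eqref{eq:afp}. In both cases $\theta$ preserves $\M_{\{v,w\}}$ and each $\M_y$ with $y\ne v,w$, and
\[
\theta(a)=p\beta(a)+(1-p)a\qquad(a\in\M_v).
\]
Note that $\st(\{v,w\})=\st(v)\cap\st(w)$. If $\theta$ were standard, \eqref{eq:standard} would give $c\in\bigcap_y\M_{\st(y)}=\mathbb C1$, so $\theta$ would be local. But the formula shows that $\theta(\M_v)$ is neither $\M_v$ nor $\M_w$.
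\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{A}]
Put $\R=\M^{1+t}$, and choose projections $e+f=1$ with $e\R e=\M$ and $f\R f=\M^t$. Identifying $f\R f$ with $\N$ through $\Theta$, we are in the setting \eqref{eq:setup}. Theorem \ref{thm:unitary} shows that $e$ and $f$ are equivalent, so $t=1$.

Now $\R=\Mat_2(\M)$, and under our identification $\Theta(a)=u_0^*au_0$ for a matrix unit $u_0\in e\R f$. Let $u$ be as in Theorem \ref{thm:unitary}. Then $\phi(a)=u^*au$ is a local isomorphism, $u_0^*u$ is a unitary of $\N$, and $\Theta=\ad(u_0^*u)\circ\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The equivalence follows from Theorem \ref{A} and Propositions \ref{prop:exotic} and \ref{prop:classical}. If $\ad(c)\circ\phi={\rm id}$ with $\phi$ local, then \eqref{eq:standard} gives $c\in\bigcap_v\M_{\st(v)}=\mathbb C1$, so $\phi={\rm id}$. Hence, in the tight case, $\Out(\M)$ is isomorphic to the group of local automorphisms. This group maps onto $\Sym(\M)$ with kernel $\prod_v\Aut(\M_v,\tau_v)$. Fixing identifications between isomorphic vertex algebras gives a splitting.
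\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Let $\sG\in{\rm CC}_1$ have $n$ cliques. Collapsing each cluster to a vertex presents $\M$ as a graph product over $\sF_n$ whose vertex algebras are the II$_1$ factors $\M_K$; compare \cite[Lemma 4.1]{CDD25}. By Lemma \ref{lem:examples}(2), this graph product is tight when $n\ge5$, and it violates (T2) when $n=4$. Apply Theorem \ref{A} and Proposition \ref{prop:exotic}, respectively.
\end{proof}

\begin{rem}\label{rem:four}
The step in \cite{CDD25} that needs $n\ge5$ is the cancellation in cyclic relations \cite[Proposition 4.2(3), Theorem 5.2]{CDD25}. It asserts that if $x_{1,2}x_{2,3}\cdots x_{n,1}=1$, with $x_{i,i+1}$ supported on $\sC_i\cup\sC_{i+1}$, then each $x_{i,i+1}$ is a product of six elements supported on clusters. When $n=4$, the non-adjacent clusters $\sC_4\cap\sC_1$ and $\sC_2\cap\sC_3$ lie both in $\sC_1\cup\sC_2$ and in $\sC_3\cup\sC_4$. So one can take $x_{2,3}=x_{4,1}=1$ and let $x_{1,2}=x_{3,4}^{-1}$ be an arbitrarily long word in these two clusters.
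\end{rem}

\begin{proof}[Proof of Corollary \ref{D}]
If $\lk(v)\subseteq\st(w)$ with $v\ne w$, then $A_\sG$ has a transvection of infinite order in $\Out(A_\sG)$. If some $\sG\setminus\st(v)$ is disconnected, then it has a partial conjugation of infinite order in $\Out(A_\sG)$ \cite{Se89,La95}. So $\sG$ satisfies the hypotheses of Lemma \ref{lem:examples}(1), and all graph products of diffuse algebras over $\sG$ are tight. Apply Theorems \ref{A} and \ref{B} with $\M_v=L(\mathbb Z)\cong L^\infty([0,1],{\rm Leb})$.
\end{proof}

\end{document}
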